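\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\law}{\mathcal L}
\newcommand{\bits}{\{0,1\}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\kl}{kl}
\DeclareMathOperator{\err}{err}

\title{Influential Coalitions of Optimal Size:\\ the Ajtai--Linial Bound Is Tight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every monotone Boolean function on $[0,1]^n$ has a coalition of
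\[
O\left(\frac n{\log n}\,\log\Bigl(1+\frac{\log(1/\eps)}{\log n}\Bigr)\right)
\le O\left(\frac{n\log(1/\eps)}{\log^2n}\right)
\]
coordinates that forces some fixed output with probability at least $1-\eps$. The first bound, capped at $n$, is optimal up to an absolute constant for all $n$ and all $\eps\le1/3$. The best previous bound was Friedgut's $O(n/(\eps\log n))$. The upper bound extends to arbitrary Boolean functions on finite product spaces. It is new even for constant $\eps$ on the uniform cube $\bits^n$, where it closes the gap between the $O(n/\log n)$ bound of Kahn, Kalai and Linial and the $\Omega(n/\log^2n)$-resilient functions of Ajtai and Linial.
\end{abstract}

\section{Introduction}

Let $f$ be a Boolean function on a product of $n$ probability spaces. For $B\subseteq[n]$ and $b\in\bits$, put
\[
P_B^b(f)=\Prob_x\bigl[\,f(y)=b\text{ for some $y$ that agrees with $x$ outside }B\,\bigr].
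\]
This is the probability that the coalition $B$ can force the output $b$. For monotone (coordinatewise nondecreasing) $f$ on $[0,1]^n$ with the uniform measure, it equals $\Prob[f(b_B,X_{-B})=b]$. We ask how large $B$ must be to guarantee $P_B^b(f)\ge1-\eps$ for at least one $b$. Logarithms are natural unless a base is shown.

\paragraph{Previous results.}
On the uniform cube $\bits^n$ and for fixed $\eps$, Kahn, Kalai and Linial~\cite{KKL} showed that $O(n/\log n)$ coordinates suffice. Ajtai and Linial~\cite{AL} constructed functions that need $\Omega(n/\log^2n)$. Closing this gap has been a long-standing problem; see~\cite{FHHHZ,CGRS}. For arbitrary product measures on $\bits^n$, Filmus, Hambardzumyan, Hatami, Hatami and Zuckerman~\cite{FHHHZ} obtained $O_\eps(n\log\log n/\log n)$.

On $[0,1]^n$, Friedgut~\cite{F04} conjectured that $o(n)$ coordinates suffice. Chattopadhyay and Gurumukhani~\cite{CG} proved this with the bound $O_\eps(n/\sqrt{\log n})$. Friedgut's note~\cite{F26} improved the bound to $O(n/(\eps\log n))$. To our knowledge no bound $o(n/\log n)$ was known in any of these settings.

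\paragraph{New results.}
We determine the answer on $[0,1]^n$ up to a constant factor, in both parameters. Put
\[
\rho(n,\eps)=\frac1{\log n}\,\log\Bigl(1+\frac{\log(1/\eps)}{\log n}\Bigr).
\]

\begin{theorem}\label{thm:main}
There are absolute constants $C,c>0$ such that the following hold for all $n\ge2$.
\begin{enumerate}
\item[(a)] For $0<\eps\le1/2$, every monotone $f:[0,1]^n\to\bits$ admits $B\subseteq[n]$ and $b\in\bits$ with
\[
P_B^b(f)\ge1-\eps,\qquad |B|\le Cn\,\rho(n,\eps)\le \frac{Cn\log(1/\eps)}{\log^2n}.
\]
\item[(b)] For $0<\eps\le1/3$, there is a monotone $f:[0,1]^n\to\bits$ for which every pair $B,b$ with $P_B^b(f)\ge1-\eps$ has $|B|\ge cn\min\{1,\rho(n,\eps)\}$.
\end{enumerate}
\end{theorem}

Thus $O(n/\log^2n)$ coordinates achieve constant error, and $O(n/\log n)$ coordinates achieve error $1/n$. A fixed fraction of the coordinates achieves error $\exp(-n^{\Omega(1)})$, whereas \cite{F26} gives $O(1/\log n)$.

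Monotonicity is not a real restriction, by the following standard fact; see \cite[Claim~2.2]{CG} for a proof.

\medskip\noindent\textbf{Compression.} \emph{Let $\Omega$ be $[0,1]$ or $\bits$, with the uniform measure. For every Borel $f:\Omega^n\to\bits$ there is a monotone $g:\Omega^n\to\bits$ with $\E g=\E f$ and $P_B^b(g)\le P_B^b(f)$ for all $B$ and $b$.}
\medskip

Every finite probability space is the image of $[0,1]$ under a step function, so we obtain the following.

\begin{corollary}\label{cor:general}
Theorem~\ref{thm:main}(a) holds for every Borel Boolean function on $[0,1]^n$, and for every Boolean function on a product of $n$ finite probability spaces. In particular it holds on $\bits^n$, so the resilience of the Ajtai--Linial functions is optimal up to a constant factor.
\end{corollary}

The target $b$ cannot be prescribed here, even on $\bits^n$: the tribes function needs $\Omega(n/\log n)$ coordinates in one of the two directions. Our method does give a new result for a prescribed target, Corollary~\ref{cor:BKK}, which answers a question of Bourgain, Kahn and Kalai~\cite{BKK}.

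\paragraph{Outline and credits.}
The main new tool is the coupling in Lemma~\ref{lem:coupling}. Roughly, suppose the edge boundary of a set is at most $K$ times its measure. However small the set is, its measure can be raised to $e^{-O(K/w)}$ by controlling $Ke^{O(w)}$ well-chosen coordinates and a random $e^{-w}$ fraction of the others. In Section~\ref{sec:local} we take a function of total influence $K$ and apply this to an averaged form of the event that a coordinate is pivotal. When $w$ is a suitable multiple of $\sqrt K$, the gain $e^{-O(K/w)}$ far exceeds the density $e^{-w}$ that is spent. This gives influential sets of size $e^{O(\sqrt K)}$, in place of the juntas of size $e^{O(K)}$ used in~\cite{F26}. Section~\ref{sec:iterate} turns this two-sided influence into progress towards one output. Sections~\ref{sec:upper} and~\ref{sec:lower} prove the two parts of Theorem~\ref{thm:main}.

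We borrow several ideas. Sliding the measure until the total influence is small, and simulating endpoint atoms by a random coalition, follow~\cite{F26}. The binary encoding is from~\cite{BKKKL,F04}. Coalitions made of heavy coordinates and random coordinates appear in~\cite{RSZ}. Applying an entropy inequality to martingale differences follows the proof of the KKL theorem by Falik and Samorodnitsky~\cite{FS}. The coordinate-by-coordinate coupling is in the spirit of Marton~\cite{Marton}, and we sample mixed strategies as in~\cite{LY}. The lower bound is a variant of the Ajtai--Linial construction, with random clauses as in~\cite{BKK}.

\section{Preliminaries}

Let $\mu_p$ be the product measure on $\bits^N$ in which each bit equals $1$ with probability $p$. We use the same symbol in every dimension, and also regard it as a distribution on subsets of $[N]$. Write $\mu_p(f)$ for the mean of $f$.

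Let $f^{S\to b}$ be the function on $\bits^N$ that overwrites the coordinates in $S$ by $b$ and then applies $f$. In an iterated restriction, the one written first prevails on the intersection. Hence, for monotone $f$,
\begin{equation}\label{eq:order}
f^{S\to0}\le f\le f^{T\to1},\qquad (f^{S\to0})^{T\to1}\le(f^{T\to1})^{S\to0}.
\end{equation}
If $f$ is monotone, $R\sim\mu_\delta$ and $\delta\le\sigma\le\min\{p,1-p\}$, then
\begin{equation}\label{eq:sprinkle}
\E_R\,\mu_p(f^{R\to1})\le\mu_{p+\sigma}(f),\qquad \E_R\,\mu_p(f^{R\to0})\ge\mu_{p-\sigma}(f).
\end{equation}
For Boolean $f$, let $\Inf_p(f)=\sum_j\mu_p(f^{j\to1}\ne f^{j\to0})$. For monotone $f$, the Margulis--Russo formula states that $\frac d{dp}\mu_p(f)=\Inf_p(f)$.

Norms are taken in $L^2(\mu_p)$. For a real function $u$, let $E_ju$ be its average over coordinate $j$, and put
\[
\chi(t)=\frac{t-p}{\sqrt{p(1-p)}},\qquad D_ju=\sqrt{p(1-p)}\,(u^{j\to1}-u^{j\to0}),\qquad \cE(u)=\sum_j\|D_ju\|^2 .
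\]
Then $u=E_ju+\chi(x_j)D_ju$. In the orthonormal basis $\chi_S=\prod_{j\in S}\chi(x_j)$ we have $\cE(u)=\sum_S|S|\hat u(S)^2$. For Boolean $f$ we have $\cE(f)=p(1-p)\Inf_p(f)\le\Inf_p(f)/4$.

We write $\law$ for the law of a random variable, $I$ for mutual information, $\KL$ for relative entropy, and $\kl(s\|t)$ for the relative entropy of two Bernoulli laws. We use the elementary bounds
\begin{equation}\label{eq:kl}
s\log\frac st-s\le\kl(s\|t)\le\frac{(s-t)^2}{t(1-t)}.
\end{equation}
For any event $\mathcal G$, data processing gives $\KL(P\|Q)\ge P(\mathcal G)\log(1/Q(\mathcal G))-\log2$. Hence
\begin{equation}\label{eq:transfer}
P(\mathcal G)\ge\tfrac12\quad\Longrightarrow\quad Q(\mathcal G)\ge\tfrac14e^{-2\KL(P\|Q)}.
\end{equation}

\section{The coupling lemma}

\begin{lemma}\label{lem:coupling}
Let $p\in[1/3,2/3]$, $w\ge4$ and $\delta=e^{-w}$. Let $u:\bits^N\to\mathbb R$ be nonzero, and put $K=\cE(u)/\|u\|^2$. There are jointly distributed $X,Y\in\bits^N$ and $H,R\subseteq[N]$ such that
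\begin{enumerate}
\item[(i)] $X$ has density $u^2/\|u\|^2$ with respect to $\mu_p$, and $X$ agrees with $Y$ outside $H\cup R$;
\item[(ii)] $\E|H|\le Ke^{4w}$;
\item[(iii)] $\KL\bigl(\law(H,Y,R)\,\big\|\,\law(H)\otimes\mu_p\otimes\mu_\delta\bigr)\le21K/w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $\|u\|=1$, and let $X$ have density $u^2$. All densities are with respect to $\mu_p$.

\emph{Step 1: a transcript.}
We define random symbols $Z_1,\dots,Z_N$ and unit vectors $\psi_0=u,\psi_1,\dots,\psi_N$. The vector $\psi_j$ is a function of $x_{>j}$, is determined by $Z_{\le j}$, and satisfies
\begin{equation}\label{eq:invariant}
\text{given $Z_{\le j}$, the string $X_{>j}$ has density $\psi_j^2$.}
\end{equation}
At step $j$ write $\psi_{j-1}=a+\chi(x_j)d$, where $a=E_j\psi_{j-1}$ and $d=D_j\psi_{j-1}$ are functions of $x_{>j}$. Given $Z_{<j}$, the string $X_{>j}$ has density $a^2+d^2$. Put
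\[
\eta_j=\|d\|^2,\qquad q_j=\frac{d(X_{>j})^2}{a(X_{>j})^2+d(X_{>j})^2},\qquad\text{so that}\quad \E[q_j\mid Z_{<j}]=\eta_j.
\]
Call $j$ \emph{heavy} if $\eta_j>e^{-4w}$, and \emph{light} otherwise. This is determined by $Z_{<j}$.
\begin{itemize}
\item If $j$ is heavy, set $Z_j=X_j$, and let $\psi_j$ be $\psi_{j-1}(X_j,\cdot)$ divided by its norm.
\item If $j$ is light, toss a fresh coin. With probability $q_j$ set $Z_j=\mathsf d$ and $\psi_j=d/\|d\|$. Otherwise set $Z_j=\mathsf a$ and $\psi_j=a/\|a\|$.
\end{itemize}
Zero denominators occur with probability zero. Both cases preserve \eqref{eq:invariant}: in the light case, the coin splits the density $a^2+d^2$ into its two summands. Let $H$ be the set of heavy coordinates. It is a function of $Z=(Z_1,\dots,Z_N)$.

For $k>j$ we have $\E[\|D_k\psi_j\|^2\mid Z_{<j}]=\|D_k\psi_{j-1}\|^2$. Indeed, the left side equals $\sum_{b}\mu_p(b)\|D_k\psi_{j-1}(b,\cdot)\|^2$ in the heavy case, and $\|D_ka\|^2+\|D_kd\|^2$ in the light case. It follows that $\E\eta_k=\|D_ku\|^2$ for every $k$, and so
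\begin{equation}\label{eq:energy}
\sum_j\E q_j=\sum_j\E\eta_j=K.
\end{equation}
Since $|H|\le e^{4w}\sum_j\eta_j$, this proves (ii).

\emph{Step 2: an information bound.}
Let $\pi_j=\Prob[X_j=1\mid Z_{<j},X_{>j}]$. With $a$ and $d$ evaluated at $X_{>j}$,
\[
\pi_j=\frac{(\sqrt p\,a+\sqrt{1-p}\,d)^2}{a^2+d^2},\qquad
\pi_j-p=\frac{d\,\bigl(2\sqrt{p(1-p)}\,a+(1-2p)d\bigr)}{a^2+d^2}.
\]
As $4p(1-p)+(1-2p)^2=1$, Cauchy--Schwarz and \eqref{eq:kl} give
\begin{equation}\label{eq:bias}
(\pi_j-p)^2\le q_j,\qquad \kl(\pi_j\|p)\le\tfrac92q_j .
\end{equation}
Put
\[
\Phi_j=\E\KL\bigl(\law(X_{>j}\mid Z_{\le j})\,\|\,\mu_p\bigr),\qquad
\Psi_j=\E\KL\bigl(\law(X_{>j}\mid Z_{<j})\,\|\,\mu_p\bigr).
\]
By the chain rule,
\[
\Phi_{j-1}=\Psi_j+\E\kl(\pi_j\|p),\qquad \Phi_j=\Psi_j+I(Z_j;X_{>j}\mid Z_{<j}).
\]
Subtract and sum over $j$. Since $\Phi_0\ge0=\Phi_N$, equations \eqref{eq:energy} and \eqref{eq:bias} yield
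\begin{equation}\label{eq:info}
\sum_jI(Z_j;X_{>j}\mid Z_{<j})\le\sum_j\E\kl(\pi_j\|p)\le\tfrac92K.
\end{equation}

Call $j$ \emph{exceptional} if it is light and $q_j>\delta^2/9$. At a light step, the probability that $Z_j=\mathsf d$ is $\eta_j$ given $Z_{<j}$, and is $q_j$ given $(Z_{<j},X_{>j})$. Hence
\[
I(Z_j;X_{>j}\mid Z_{<j})\ge\E\bigl[\mathbf 1_{j\text{ light}}\kl(q_j\|\eta_j)\bigr]
\ge\E\bigl[\mathbf 1_{j\text{ exceptional}}\kl(q_j\|\eta_j)\bigr].
\]
For exceptional $j$, \eqref{eq:kl} gives $\kl(q_j\|\eta_j)\ge q_j(2w-\log9-1)\ge wq_j$. Together with \eqref{eq:bias} and \eqref{eq:info}, this shows
\begin{equation}\label{eq:exceptional}
\sum_j\E\bigl[\mathbf 1_{j\text{ exceptional}}\kl(\pi_j\|p)\bigr]\le\frac92\cdot\frac{9K}{2w}\le\frac{21K}w .
\end{equation}

\emph{Step 3: generating $X$ backwards.}
If $j$ is light, then $Z_j,\dots,Z_N$ are produced from $Z_{<j}$, $X_{>j}$ and fresh coins, without looking at $X_j$. Therefore
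\[
\Prob[X_j=1\mid Z,X_{>j}]=\pi_j\qquad\text{for light }j.
\]
Now sample $Z$ first, and then generate bits $(X_j,Y_j,R_j)$ for $j=N,N-1,\dots,1$, with fresh randomness at each step. When we reach $j$, its type and the number $\pi_j$ are already determined.
\begin{itemize}
\item If $j$ is heavy, set $X_j=Z_j$ and draw $(Y_j,R_j)\sim\mu_p\otimes\mu_\delta$.
\item If $j$ is exceptional, draw $(Y_j,R_j)\sim\mu_{\pi_j}\otimes\mu_\delta$ and set $X_j=Y_j$.
\item Otherwise draw $(Y_j,R_j)\sim\mu_p\otimes\mu_\delta$. If $R_j=0$, set $X_j=Y_j$. If $R_j=1$, let $X_j$ be a fresh bit of mean $p+(\pi_j-p)/\delta$. This number lies in $[0,1]$, since $|\pi_j-p|\le\delta/3$ by \eqref{eq:bias}.
\end{itemize}
In each case $X_j$ has the correct conditional law, so $(Z,X)$ has the same law as in Step~1. With $R=\{j:R_j=1\}$, property (i) holds.

By the chain rule and the convexity of relative entropy,
\[
\E\KL\bigl(\law(Y,R\mid Z)\,\|\,\mu_p\otimes\mu_\delta\bigr)
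\le\sum_j\E\KL\bigl(\law(Y_j,R_j\mid Z,X_{>j},Y_{>j},R_{>j})\,\|\,\mu_p\otimes\mu_\delta\bigr).
\]
The right side is exactly the left side of \eqref{eq:exceptional}. Since $H$ is a function of $Z$, (iii) follows by data processing.
\end{proof}

\section{Influential sets of size $\exp(O(\sqrt K))$}\label{sec:local}

In this section $p\in[1/3,2/3]$, $K\ge3$, and $f:\bits^N\to\bits$ satisfies
\begin{equation}\label{eq:hyp}
V:=\Var_{\mu_p}(f)>0,\qquad \Inf_p(f)\le KV.
\end{equation}
We construct a single distribution on small sets that is influential for all monotone functions near $f$.

\begin{lemma}\label{lem:local}
Assume \eqref{eq:hyp} and let $w\ge4$. There is a random set $H$, always of size at most $2Ke^{4w}$, with the following property. If $R\sim\mu_{e^{-w}}$ is independent of $H$, then every monotone Boolean $g$ with $\mu_p(f\ne g)\le V/32$ satisfies
\[
\E\bigl[\mu_p(g^{H\cup R\to1})-\mu_p(g^{H\cup R\to0})\bigr]\ge\frac{e^{-11K/w}}{16K}.
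\]
\end{lemma}

\begin{proof}
Let $u_i=E_1\cdots E_{i-1}D_if$ and $v_i=E_1\cdots E_{i-1}D_ig$. These are functions on $\bits^N$ that depend only on $x_{>i}$, and $u_i=\sum_{S:\,\min S=i}\hat f(S)\chi_{S\setminus\{i\}}$. Hence
\[
\sum_i\|u_i\|^2=V,\qquad \sum_i\cE(u_i)\le\cE(f)\le\frac{KV}4,\qquad \sum_i\|u_i-v_i\|^2=\Var(f-g)\le\frac V{32}.
\]
Also $\sum_i\mu_p(|u_i|)\le\sum_i\mu_p(|D_if|)\le KV/2$.

Choose an index $\iota$ with $\Prob[\iota=i]=\|u_i\|^2/V$, and apply Lemma~\ref{lem:coupling} to $u_\iota$ to obtain $(X,Y,H_0,R)$. Let $P$ be the law of $(\iota,H_0,Y,R)$, and let $Q=\law(\iota,H_0)\otimes\mu_p\otimes\mu_{e^{-w}}$. Averaging over $\iota$ gives
\[
\E|H_0|\le\tfrac14Ke^{4w},\qquad \KL(P\|Q)\le\frac{21K}{4w}.
\]
Set $H=H_0\cup\{\iota\}$ if $|H_0|\le Ke^{4w}$, and $H=\emptyset$ otherwise. The law of $H$ does not depend on $g$.

Since $\Prob[\iota=i,X=x]=u_i(x)^2\mu_p(x)/V$, we have
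\begin{align*}
\Prob\Bigl[|u_\iota(X)|<\frac1{4K}\Bigr]&\le\frac1{4KV}\sum_i\mu_p(|u_i|)\le\frac18,\\
\Prob\Bigl[|v_\iota(X)|<\frac12|u_\iota(X)|\Bigr]&\le\frac4V\sum_i\|u_i-v_i\|^2\le\frac18 .
\end{align*}
Also $\Prob[|H_0|>Ke^{4w}]\le1/4$. Let $\mathcal G$ be the event that $|H_0|\le Ke^{4w}$ and that some $x$ agreeing with $Y$ outside $H_0\cup R$ has $|v_\iota(x)|\ge1/(8K)$. Taking $x=X$ shows that $P(\mathcal G)\ge1/2$. By \eqref{eq:transfer},
\[
Q(\mathcal G)\ge\tfrac14e^{-11K/w}.
\]

Now work under $Q$. The event $\mathcal G$ is determined by $(\iota,H_0,R,Y_{>\iota})$. Condition on a value of this tuple in $\mathcal G$, and fix a witness $x_{>\iota}$. The string $Y_{<\iota}$ still has law $\mu_p$, and
\[
\frac1{8K}\le|v_\iota(x)|\le\frac12\,\Prob_{Y_{<\iota}}\bigl[g(Y_{<\iota},1,x_{>\iota})\ne g(Y_{<\iota},0,x_{>\iota})\bigr].
\]
Both points on the right agree with $Y$ outside $H\cup R$. If $g$ differs on them, monotonicity gives $g^{H\cup R\to1}(Y)-g^{H\cup R\to0}(Y)=1$. This therefore happens with $Q$-probability at least $Q(\mathcal G)/(4K)$.
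\end{proof}

A hybrid argument amplifies this gain to a constant multiple of $V$.

\begin{proposition}\label{prop:amplify}
Assume \eqref{eq:hyp}. There is a random set $H$, always of size at most $e^{31\sqrt K}$, such that every monotone Boolean $g$ with $\mu_p(f\ne g)\le V/64$ satisfies
\[
\E\bigl[\mu_{p+1/K}(g^{H\to1})-\mu_{p-1/K}(g^{H\to0})\bigr]\ge\frac V{128}.
\]
\end{proposition}

\begin{proof}
Take $w=6\sqrt K$. The bound in Lemma~\ref{lem:local} is then at least $\gamma=e^{-2\sqrt K}/(16K)$. Let $M=\lceil2/\gamma\rceil\le33Ke^{2\sqrt K}$, and let $(H_k,R_k)$, $1\le k\le M$, be independent copies of the pair in that lemma. Put $H=\bigcup_kH_k$. The inequality $e^t\ge et$ gives $33K^2\le e^{4\sqrt K}$, so
\begin{equation}\label{eq:sizes}
|H|\le66K^2e^{26\sqrt K}\le e^{31\sqrt K},\qquad Me^{-w}\le1/K.
\end{equation}

Let $T_k=H_k\cup R_k$, and write $T_{<k},T_{\le k},T_{>k}$ for the corresponding unions. Define
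\[
G_k=(g^{T_{\le k}\to1})^{T_{>k}\to0}\quad(0\le k\le M),\qquad
g_k=(g^{T_{<k}\to1})^{T_{>k}\to0}\quad(1\le k\le M),
\]
and let $\Gamma=\E\,\mu_p(G_M-G_0)$. The set $\bigcup_kR_k$ is independent of $H$, and contains each coordinate independently with the same probability, which is at most $1/K$ by \eqref{eq:sizes}. By \eqref{eq:sprinkle}, it is enough to show that $\Gamma\ge V/128$.

Suppose that $\Gamma<V/128$. Both $g$ and $g_k$ lie between $G_0$ and $G_M$, so $\E\,\mu_p(g_k\ne g)\le\Gamma$. With probability at least $1/2$ we thus have $\mu_p(g_k\ne g)\le V/64$, and then $\mu_p(g_k\ne f)\le V/32$. The function $g_k$ is monotone and independent of $T_k$. Moreover $G_{k-1}=g_k^{T_k\to0}$, and $G_k\ge g_k^{T_k\to1}$ by \eqref{eq:order}. In particular $G_k\ge G_{k-1}$ always. Applying Lemma~\ref{lem:local} conditionally on $g_k$, we get
\[
\E\,\mu_p(G_k-G_{k-1})\ge\gamma/2 .
\]
Summing over $k$ gives $\Gamma\ge M\gamma/2\ge1$, a contradiction.
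\end{proof}

\section{Forcing one output}\label{sec:iterate}

Throughout this section $N\ge3$ and $f:\bits^N\to\bits$ is monotone. We track the probability of output $0$ when an opponent may set up to $s$ coordinates to $0$:
\[
\err(f;s,p)=\max_{|S|\le s}\mu_p(f^{S\to0}=0).
\]
This is nondecreasing in $s\ge0$ and nonincreasing in $p$.

We use the following \emph{sampling principle} twice. Let $s\ge1$. Suppose that a random set of size at most $s$ ``defeats'' each fixed $S\subseteq[N]$ with $|S|\le s$ with probability at least $\theta$. There are fewer than $N^{2s}$ such $S$. By a union bound, some list of $\lceil2s\theta^{-1}\log N\rceil$ samples contains, for every $S$, a set that defeats it. The union of this list has size at most $3s^2\theta^{-1}\log N$.

The first lemma selects the target. Let $f^*(x)=1-f(\mathbf 1-x)$ be the dual of $f$, which is also monotone.

\begin{lemma}\label{lem:start}
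For $s\ge1$, there are $h\in\{f,f^*\}$ and a set $T$ with $|T|\le6s^2\log N$ and $\err(h^{T\to1};s,\frac12)\le\frac12$.
\end{lemma}

\begin{proof}
Two players simultaneously choose sets $T$ and $S$ of size at most $s$. The first player wins if $\mu_{1/2}((f^{T\to1})^{S\to0})\ge1/2$, and the second wins otherwise. By the minimax theorem, one of them has a mixed strategy that wins with probability at least $1/2$ against every choice of the other. Apply the sampling principle to that strategy, and let $U$ be the resulting union.

If it is the first player's strategy, monotonicity gives $\err(f^{U\to1};s,\frac12)\le\frac12$. Otherwise, for all $|T|\le s$, monotonicity and \eqref{eq:order} give
\[
\mu_{1/2}\bigl((f^{U\to0})^{T\to1}\bigr)\le\mu_{1/2}\bigl((f^{T\to1})^{U\to0}\bigr)<\tfrac12 .
\]
Dualizing, we get $\err((f^*)^{U\to1};s,\frac12)\le\frac12$.
\end{proof}

The next lemma reduces the error by a constant factor. We will use it with $\Delta=O(1/\log^2N)$. Put $c_0=2^{-10}$.

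\begin{lemma}\label{lem:step}
Let $\frac13\le p<p+\Delta\le\frac23$, $s\ge e^{54/\sqrt\Delta}$ and $0<\alpha\le\frac12$. If $\err(f;3s,p)\le\alpha$, then there is a set $T$ with
\[
|T|\le3c_0^{-1}s^2\log N,\qquad \err(f^{T\to1};s,p+\Delta)\le(1-c_0)\alpha .
\]
\end{lemma}

\begin{proof}
We may assume that $T=\emptyset$ does not work. Then some $f_0=f^{S_0\to0}$ with $|S_0|\le s$ has $\mu_{p+\Delta}(f_0)<1-\alpha+c_0\alpha$. Hence, for all $|S|\le2s$ and $r\in[p,p+\Delta]$,
\begin{equation}\label{eq:flat}
1-\alpha\le\mu_r(f_0^{S\to0})\le\mu_r(f_0)\le1-\alpha+c_0\alpha .
\end{equation}
By the Margulis--Russo formula and the mean value theorem, some $r\in[p+\Delta/3,p+2\Delta/3]$ has $\Inf_r(f_0)\le3c_0\alpha/\Delta$. By \eqref{eq:flat}, $V=\Var_{\mu_r}(f_0)\ge\alpha/4$. So $f_0$ satisfies \eqref{eq:hyp} at bias $r$, with $K=3/\Delta$. Let $H$ be the random set from Proposition~\ref{prop:amplify}. Its size is at most $e^{31\sqrt{3/\Delta}}\le s$.

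Fix $S$ with $|S|\le s$, and let $g=f_0^{S\to0}\le f_0$. By \eqref{eq:flat}, $\mu_r(f_0\ne g)\le c_0\alpha\le V/64$. Also by \eqref{eq:flat}, $\mu_{r-1/K}(g^{H\to0})\ge1-\alpha$ for every value of $H$. Since $r+1/K\le p+\Delta$, the proposition gives
\[
\E\,\mu_{p+\Delta}(g^{H\to1}=0)\le\alpha-\frac V{128}\le(1-2c_0)\alpha .
\]
Say that $H$ defeats $S$ if $\mu_{p+\Delta}(g^{H\to1}=0)\le(1-c_0)\alpha$. By Markov's inequality this has probability at least $c_0$.

Let $T$ be the union given by the sampling principle. Each $S$ with $|S|\le s$ is defeated by some $H\subseteq T$, and by \eqref{eq:order},
\[
(f^{T\to1})^{S\to0}\ge(f^{S\to0})^{T\to1}\ge(f_0^{S\to0})^{H\to1}.
\]
This proves the required bound.
\end{proof}

The third lemma squares the error. We will use it with $\Delta=O(1/\log N)$.

\begin{lemma}\label{lem:square}
Let $w\ge4$, $\Delta=84/w$, $\frac13\le p<p+\Delta\le\frac23$, $s\ge0$ and $\lambda\ge3$. If $\err(f;s+\lambda e^{5w},p)\le e^{-\lambda}$, then $\err(f;s,p+\Delta)\le e^{-2\lambda}$.
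\end{lemma}

\begin{proof}
Suppose that $|S|\le s$ and that the decreasing set $A=\{f^{S\to0}=0\}$ has $\mu_{p+\Delta}(A)>e^{-2\lambda}$. On $[p+\Delta/2,p+\Delta]$, the function $r\mapsto-\log\mu_r(A)$ takes values in $[0,2\lambda]$ and has derivative $\Inf_r(\mathbf 1_A)/\mu_r(A)$. Choose $r$ in this interval at which the derivative is at most $4\lambda/\Delta$.

Apply Lemma~\ref{lem:coupling} at bias $r$ to $u=\mathbf 1_A$. Here $K\le\lambda/\Delta=\lambda w/84$. So the relative entropy in (iii) is at most $\lambda/4$, and $|H|\le\lambda e^{5w}$ with probability at least $1/2$. Setting the coordinates of $Y$ in $H\cup R$ to $0$ gives a point below $X\in A$, so $f^{S\cup H\cup R\to0}(Y)=0$ almost surely. By \eqref{eq:transfer} and averaging, there is a fixed $H$ with $|H|\le\lambda e^{5w}$ and
\[
\E_{R\sim\mu_{e^{-w}}}\,\mu_r(f^{S\cup H\cup R\to0}=0)\ge\tfrac14e^{-\lambda/2}>e^{-\lambda}.
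\]
Since $r-e^{-w}\ge p$, \eqref{eq:sprinkle} gives $\mu_p(f^{S\cup H\to0}=0)>e^{-\lambda}$, contrary to the hypothesis.
\end{proof}

\begin{theorem}\label{thm:threshold}
There are absolute constants $C_1,N_0$ with the following property. Let $N\ge N_0$, $0<\eps\le1/2$, and $\sigma=C_1\rho(N,\eps)\le1/6$. For every monotone $f:\bits^N\to\bits$ there is a set $T$ with $|T|\le\sqrt N$ such that
\[
\mu_{1/2+\sigma}(f^{T\to1})\ge1-\eps\qquad\text{or}\qquad\mu_{1/2-\sigma}(f^{T\to0})\le\eps .
\]
\end{theorem}

\begin{proof}
Write $L=\log N$, $\ell=\log(1/\eps)$ and $\rho=\rho(N,\eps)$. We raise the bias from $1/2$ in two phases, by a total of $O(\rho)$, where the implied constant does not depend on $C_1$. Choose $C_1\ge10$ larger than this constant. Then every bias used lies in $[\frac12,\frac12+\sigma]\subseteq[\frac13,\frac23]$.

\emph{Phase 1.} Put
\[
s_k=3^{-k}N^{1/5},\qquad \Delta=(540/L)^2,\qquad k_1=\min\{\lfloor L/11\rfloor,\lceil\ell/c_0\rceil\}.
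\]
For $k\le k_1$ we have $s_k\ge N^{1/10}=e^{54/\sqrt\Delta}$. The statement is invariant under duality, so by Lemma~\ref{lem:start} we may assume that $\err(f^{T_0\to1};s_0,\frac12)\le\frac12$ with $|T_0|\le6s_0^2L$. Starting from $f^{T_0\to1}$, apply Lemma~\ref{lem:step} with $s=s_k$ and $\alpha=\frac12(1-c_0)^{k-1}$, for $k=1,\dots,k_1$. We obtain $g=f^{T\to1}$ with
\[
|T|=O\Bigl(L\sum_{k\ge0}s_k^2\Bigr)=O(N^{2/5}L),\qquad
\err\bigl(g;N^{1/10},\tfrac12+k_1\Delta\bigr)\le e^{-c_0k_1}.
\]
Thus $|T|\le\sqrt N$ for large $N$. The bias has increased by $k_1\Delta=O(\min\{\ell,L\}/L^2)$. This is $O(\rho)$, because $\min\{x,1\}\le2\log(1+x)$. If $c_0k_1\ge\ell$, we are done.

\emph{Phase 2.} Otherwise $k_1=\lfloor L/11\rfloor$, and $\lambda_0=c_0k_1$ satisfies $\ell>\lambda_0\ge c_0L/12\ge3$ for large $N$. Let $k_2=\lceil\log_2(\ell/\lambda_0)\rceil$. Apply Lemma~\ref{lem:square} to $g$ with $w=L/100$ and $\lambda=2^j\lambda_0$, for $j=0,\dots,k_2-1$. These applications reduce the parameter $s$ by a total of
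\[
\sum_{j<k_2}2^j\lambda_0N^{1/20}\le2\ell N^{1/20}.
\]
This is at most $N^{1/10}$ for large $N$, since $\rho\le1/60$ implies $\ell\le LN^{1/60}$. So all the applications are legitimate. The bias increases by $8400k_2/L$. As $\ell/L\ge c_0/12$, we have $k_2=O(\log(1+\ell/L))$, so this increase is $O(\rho)$. At the final bias, $g$ equals $0$ with probability at most $\exp(-2^{k_2}\lambda_0)\le\eps$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}(a)}\label{sec:upper}

Let $m=\lceil\log_2n\rceil$, $N=mn$ and $\sigma=C_1\rho(N,\eps/2)$. The function $\rho$ is decreasing in its first argument, and $\log(2/\eps)\le2\log(1/\eps)$. Hence $\sigma\le2C_1\rho(n,\eps)$. Also $\sigma=\Omega(1/\log^2n)$. If $n$ is bounded or $\sigma>1/10$, then $B=[n]$ satisfies the theorem for large enough $C$. So assume that $\sigma\le1/10$, and that $n$ is large enough that $N\ge N_0$, $2^{-m}\le\sigma$ and $\sqrt N\le\sigma n$.

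For $y\in\bits^m$ let $W(y)=\sum_{k=1}^m2^{-k}y_k$. For $z\in[0,1]$, the event $\{W\le z\}$ is an initial segment of the lexicographic order. Bit $k$ can be pivotal for it only if the first $k-1$ bits agree with the last string of the segment. So for $p\in[1/3,2/3]$ its total influence is at most $\sum_{k\ge1}(2/3)^{k-1}=3$. By the Margulis--Russo formula,
\[
|\mu_p(W\le z)-z|\le2^{-m}+3\sigma\le4\sigma\qquad\text{whenever }|p-\tfrac12|\le\sigma .
\]
Let $\phi(y)$ be the point of $[0,1]$ nearest to $(W(y)-4\sigma)/(1-8\sigma)$. For these $p$ and for $0\le t<1$,
\[
(1-8\sigma)t\le\mu_p(\phi\le t)\le(1-8\sigma)t+8\sigma .
\]
Let $\nu_b$ be the law of a variable that equals $b$ with probability $8\sigma$ and is otherwise uniform on $[0,1]$. The last display says that the law of $\phi$ lies between $\nu_0$ and $\nu_1$ in the stochastic order.

Apply Theorem~\ref{thm:threshold}, with error $\eps/2$, to the monotone function $f(\phi(y^1),\dots,\phi(y^n))$ of $N$ bits. It gives a target $b$ and a set $T$ of at most $\sqrt N$ bits. Let $S\subseteq[n]$ index the blocks that meet $T$. Move the coordinates in $S$ all the way to $b$, and replace the law of every other coordinate by $\nu_b$. Both changes favour the output $b$, so
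\[
\Prob_{X\sim\nu_b^{\otimes n}}[f(b_S,X_{-S})\ne b]\le\eps/2 .
\]
Equivalently, $\E_R[1-P^b_{S\cup R}(f)]\le\eps/2$, where $R\subseteq[n]$ has law $\mu_{8\sigma}$. Since $|R|\le16\sigma n$ with probability at least $1/2$, some such $R$ has $P^b_{S\cup R}(f)\ge1-\eps$. The coalition $B=S\cup R$ has size at most $17\sigma n\le34C_1n\rho(n,\eps)$. \qed

\section{Proof of Theorem~\ref{thm:main}(b)}\label{sec:lower}

For bounded $n$, the function $\mathbf 1[x_1\ge1/2]$ requires $|B|\ge1$, which suffices if $c$ is small. So let $n$ be large; every $o(1)$ below is uniform in $\eps$. By compression, it is enough to construct a Borel function. Put
\[
k=\Bigl\lfloor\frac{n\min\{1,\rho(n,\eps)\}}{216}\Bigr\rfloor,\qquad r=\frac kn,\qquad w=\lceil4\log_2n\rceil,
\]
\[
\Lambda=3\log n,\qquad J=\Bigl\lceil\frac{\Lambda2^w}{(1-r)^w}\Bigr\rceil,\qquad \theta=\Bigl(\frac{1+r}{1-r}\Bigr)^w .
\]

\paragraph{The function.}
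There are $3n^3$ \emph{tests}. Each test has $J$ \emph{clauses}, and each clause has $w$ \emph{slots}. All slots are distinct. Each slot is owned by one of the $n$ coordinates. A coordinate fills its slots with distinct binary digits of its value, so a uniform input fills all slots with independent fair bits. A test \emph{passes} if each of its clauses contains a $1$. The output is the parity of the index of the first test that passes, or $0$ if none passes.

Fix $B$ with $|B|=k$. For a clause $D$, let $t_D$ be the number of its slots owned by $B$, and let $\xi_D=2^{t_D-w}$. Let $\alpha_j$ be the probability that $B$ is able to make test $j$ pass. Let $\beta_j$ be the probability that test $j$ passes whatever $B$ does. With $D$ ranging over the clauses of test $j$,
\[
\alpha_j=(1-2^{-w})^{\#\{D:\,t_D=0\}},\qquad \beta_j=\prod_D(1-\xi_D).
\]

\paragraph{Choosing the owners.}
Choose all owners independently and uniformly. The $t_D$ are then independent binomial variables with parameters $w$ and $r$.

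In one test, the number of clauses with $t_D=0$ has mean at least $\Lambda2^w\ge3n^4\log n$. By the Chernoff bound it is at least $(1-1/n)\Lambda2^w$, except with probability at most $e^{-n^2}$. When it is,
\begin{equation}\label{eq:alpha}
\alpha_j\le\alpha:=e^{-(1-1/n)\Lambda}=(1+o(1))n^{-3}.
\end{equation}

Next, $\E\xi_D=2^{-w}(1+r)^w$ and $\E\xi_D^2=4^{-w}(1+3r)^w$. Since $r\le1/100$, the sums over one test satisfy
\[
\E\sum_D\xi_D\le\Lambda\theta+o(1),\qquad
\E\sum_D\xi_D^2\le2\Lambda\Bigl(\frac{1+3r}{2(1-r)}\Bigr)^w\le2\Lambda\,2^{-0.9w}\le n^{-3}.
\]
Call a test \emph{good} if $\sum_D\xi_D^2\le n^{-2}$ and $\sum_D\xi_D$ exceeds its mean by at most $1/n$. By the inequalities of Markov and Chebyshev, a test is good with probability at least $1-2/n$. In a good test every $\xi_D\le1/n$, so
\begin{equation}\label{eq:beta}
\beta_j\ge\exp\Bigl(-\sum_D\xi_D-\sum_D\xi_D^2\Bigr)\ge(1-o(1))n^{-3\theta}.
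\end{equation}
The tests are independent. By the Chernoff bound, all but $12n^2$ of them are good, except with probability at most $e^{-2n^2}$.

There are at most $2^n$ sets $B$. By a union bound we can fix the owners so that, for every $B$ of size $k$, all tests satisfy \eqref{eq:alpha} and all but $12n^2$ tests satisfy \eqref{eq:beta}.

\paragraph{No coalition of size $k$ succeeds.}
Fix $B$ of size $k$ and $b\in\bits$. Consider the event that, whatever $B$ does, tests $1,\dots,j-1$ fail and test $j$ passes. These events are disjoint, and the $j$th has probability at least $(1-\alpha)^{j-1}\beta_j$. Summing over the good $j$ of parity $1-b$, we get
\begin{align*}
1-P_B^b(f)&\ge(1-o(1))\,n^{-3\theta}\Biggl(\sum_{\substack{1\le j\le3n^3\\ j\not\equiv b\ (\mathrm{mod}\ 2)}}(1-\alpha)^{j-1}-12n^2\Biggr)\\
&=\Bigl(\frac{1-e^{-3}}2-o(1)\Bigr)n^{-3(\theta-1)}\ \ge\ 0.45\,n^{-3(\theta-1)}.
\end{align*}
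Since $w\le6\log n$ and $r\le\rho(n,\eps)/216$,
\[
\theta\le e^{3rw}\le\Bigl(1+\frac{\log(1/\eps)}{\log n}\Bigr)^{1/12}\le1+\frac{\log(1/\eps)}{12\log n}.
\]
Therefore $1-P_B^b(f)\ge0.45\,\eps^{1/4}>\eps$, because $\eps^{3/4}\le3^{-3/4}<0.44$. Smaller coalitions do no better. So a successful coalition has at least $k+1>n\min\{1,\rho(n,\eps)\}/216$ members. \qed

\section{A prescribed target of very small probability}

Let $f:\bits^n\to\bits$, with the uniform measure. Bourgain, Kahn and Kalai~\cite{BKK} proved that if $\E f\ge n^{-A}$, then some coalition of size $(1/2-\delta_A)n$, with $\delta_A>0$, forces $1$ with probability $0.9$. They asked whether there are functions of polynomially small mean for which no coalition of size $0.1n$ forces $1$ with probability $\Omega(1)$; see their introduction and Question~2.6. Lemma~\ref{lem:square} shows that there are none.

\begin{corollary}\label{cor:BKK}
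For every $\eta>0$ there is $a>0$ such that, for large $n$, every $f:\bits^n\to\bits$ with $\E f\ge\exp(-n^a)$ has a coalition $B$ with $|B|\le\eta n$ and $P_B^1(f)\ge1-\eta$.
\end{corollary}

\begin{proof}
After exchanging the outputs and compressing, we may assume that $f$ is monotone, that $\mu_{1/2}(f=0)\ge\exp(-n^a)$, and that the target is $0$. Put $w=(\log n)/100$, $\Delta=84/w$, $k=\lceil a\log_2n\rceil$ and $p=1/2-k\Delta$. For large $n$ we have $k\Delta=O(a)$. For small $a$ we thus have $p\ge1/3$ and $3\cdot2^ke^{5w}\le\sqrt n$.

If $\err(f;\sqrt n,p)\le e^{-3}$, then $k$ applications of Lemma~\ref{lem:square} give $\mu_{1/2}(f=0)\le\exp(-3n^a)$, which is false. So some $S$ with $|S|\le\sqrt n$ has $\mu_p(f^{S\to0}=0)>e^{-3}$. Equivalently, $\E_RP^0_{S\cup R}(f)>e^{-3}$ for $R\sim\mu_{2k\Delta}$. By Markov's inequality, some $R$ with $|R|\le200k\Delta n=O(an)$ has $P^0_{S\cup R}(f)\ge e^{-3}-0.01>0.03$.

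By~\cite{KKL}, an output of probability at least $0.03$ on the uniform cube can be forced with probability $1-\eta$ by $O_\eta(n/\log n)$ coordinates. Apply this to $f^{S\cup R\to0}$, and add these coordinates to $S\cup R$. For small $a$ and large $n$, the total size is at most $\eta n$.
\end{proof}

\end{document}
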